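\documentclass[review]{elsarticle}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Nb}{\mathrm{Nb}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\DSPACE}{\mathrm{DSPACE}}
\newcommand{\polylogspace}{\mathrm{PolylogSpace}}

\begin{document}

\begin{frontmatter}

\title{Graph Canonization in Square-Root Space and the Descriptive Complexity of Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a canonical form of a graph with $n$ vertices can be computed
deterministically in space $\sqrt{n}\,(\log n)^{O(1)}$. In particular, graph
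isomorphism is decidable within this space. As far as we know, no bound of the form
$n^{1-\varepsilon}$ was previously available. It follows that, for every rational
$\alpha>1/2$, there is a logic that captures $\DSPACE[n^{\alpha}]$ on unordered graphs,
and more generally on unordered structures with binary relations, unary functions and
constants. The main ingredient is a canonization algorithm for colored graphs whose
space is linear, up to polylogarithmic factors, in the size of the largest color class.
The existence of a logic for $\polylogspace$ on unordered graphs remains open.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Descriptive complexity looks for logics that define exactly the queries of a given
complexity class. For deterministic classes, the known solutions usually assume that the
input comes with a linear order. This is so for the characterization of polynomial time
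by fixed point logic~\cite{Imm86,Var82}. It is also so for the characterizations of
polylogarithmic time and space by index logic, due to Ferrarotti, Gonz\'alez, Turull
Torres, Van den Bussche and Virtema~\cite{FGTVV}. The order is an artifact of the way a
structure is stored, and one would like to capture precisely those queries that do not
depend on it. Gurevich~\cite{Gur88} formulated this problem for polynomial time, and
Ferrarotti et al.\ close their paper by raising it for polylogarithmic time.

Here we study the problem for sublinear space. As in~\cite{FGTVV}, space is measured in
the size $n$ of the domain. The standard way to remove the order is to compute a
\emph{canonical form}, that is, an ordered copy of the input that depends only on its
isomorphism type. With $O(n\log n)$ bits this is easy: try all orders and keep the least
copy. With fewer than $n$ bits, a machine cannot store an order, an isomorphism, or even
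an arbitrary set of vertices.

We show that $\sqrt n\,(\log n)^{O(1)}$ bits nevertheless suffice for all graphs
(Theorem~\ref{thm:main}). Hence the order-invariant queries on graphs are captured by a
logic for every constructible space bound from this one upwards
(Theorem~\ref{thm:logic}). Both results are unconditional. We do not reach
polylogarithmic space.

The proof has two parts. The first canonizes graphs with color classes of size at most
$b$ in space $b\,(\log n)^{O(1)}$. As usual, we maintain a group of admissible
relabelings and shrink it until it fixes the graph. The classical algorithms visit the
pairs of color classes one after another. We give instead an operation, computable in
polylogarithmic space, that shrinks the group on all unfinished pairs \emph{at once}. It
needs to know the local automorphism group of each pair. Recomputing these groups after
every round would be too expensive, so we update them at a cost proportional to the
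progress made on the pair.

The second part reduces arbitrary graphs to the case $b=\lceil\sqrt n\,\rceil$. There are
at most $\sqrt n$ larger classes, so we can afford to guess polylogarithmically many
vertices for each. This splits a class unless a large alternating group acts on it. In
that case, either automorphisms of small support show that no guess is needed, or one
sample of about $\sqrt n$ vertices, shared by all classes, breaks the apparent symmetry.

\paragraph{Related work}
Babai and Luks~\cite{BL83} canonize graphs in time $\exp(n^{1/2+o(1)})$, by combining the
group-theoretic method of Luks~\cite{Luk82} with the valence reduction of
Zemlyachenko~\cite{ZKT85}. Our space bound matches the logarithm of this time bound.
Babai brought the time down to quasipolynomial, first for isomorphism~\cite{Bab16} and
then for canonization~\cite{Bab19}, and a recent preprint~\cite{HJ26} announces
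$n^{O(\log n)}$ for isomorphism. These algorithms store permutations of the whole vertex
set and make long chains of dependent recursive calls. They do not run in sublinear space.

Small space bounds are known for special classes. Logarithmic space suffices for
trees~\cite{Lin92}, planar graphs~\cite{DLNTW} and graphs of bounded tree
width~\cite{ES}. For bounded color classes, Luks~\cite{Luk86} placed isomorphism in NC.
His reduction to pointwise stabilizers, together with the parallel algorithms of Babai,
Luks and Seress~\cite{BLS87}, gives space $(b\log n)^{O(1)}$ for classes of size $b$.
This is the closest predecessor of our first part, where the linear dependence on $b$ is
essential. Levet~\cite{Lev26} gives recent parallel algorithms for instances of
logarithmic size. As for lower bounds, graph isomorphism is hard for the class
DET~\cite{Tor04}.

On the logical side, Chen and Flum~\cite{CF11} relate order-invariant logics for
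logarithmic space to listings of easy sets of tautologies. Goenka and
Thakkar~\cite{GT26} define a canonical form of all graphs with second-order modular
quantifiers, and evaluate it in polynomial time with a modular counting oracle.

We use several known tools. Working along a short normal series with semisimple factors
goes back to~\cite{Luk86,BLS87}, and our treatment of supplements of these factors is
close to the theory of crowns of Gasch\"utz~\cite{Gas62}. The test sets and growing
windows of Section~\ref{sec:cert} are Babai's local certificates~\cite{Bab16}; what we
add is the sample that keeps them small. Lemma~\ref{lem:zem} is a one-round version of
Zemlyachenko's reduction. Several of the cited results depend on the classification of
finite simple groups.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, $\log n$ for $\lceil\log_2 n\rceil$, and $\Ot(f)$ for
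$f\cdot(\log n)^{O(1)}$. We assume that $n$ exceeds a suitable constant, since smaller
inputs can be treated by exhaustive search.

Graphs are finite and simple, and $\Nb(v)$ is the set of neighbors of $v$. Vertices carry
\emph{colors}, which are numbers that isomorphisms must preserve. A \emph{canonical form}
maps each colored graph to an isomorphic one on an initial segment of the positive
integers, and maps isomorphic graphs to equal ones. To \emph{refine} a coloring by a
function $f$ with ordered values is to recolor each $v$ by the rank of the pair formed by
its color and $f(v)$. To \emph{individualize} a tuple of vertices is to refine by
position in the tuple. We remember which original color each new color comes from, so a
copy of a refined graph yields a copy of the original one.

Intermediate results will be too long to store. We recompute their bits on demand, which
gives the following standard fact.

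\begin{fact}\label{fact:comp}
Suppose that a transformation is applied repeatedly to the input until it signals
termination, that all intermediate strings have length bounded by a fixed polynomial in
$n$, and that the $i$-th application uses space $s_i\geq\log n$. Then the final string is
computable in space $O(\sum_i s_i)$.
\end{fact}

Permutations act on the right. If $\Delta$ is invariant under a group $G$, then
$G^\Delta$ is the group induced on $\Delta$. It is a \emph{giant} if it contains
$\Alt(\Delta)$. A \emph{section} is a quotient of a subgroup. We refer to~\cite{DM96} for
standard facts on permutation groups. We also use Scott's lemma~\cite{Sco80}: a subgroup
of a direct product of nonabelian simple groups that projects onto each factor is a
direct product of full diagonal subgroups, over some partition of the factors.

Groups are given by lists of generators. We call a task \emph{easy} if it can be carried
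out deterministically in polylogarithmic space. Everything in NC is easy, and so is a
composition of polylogarithmically many easy steps as in Fact~\ref{fact:comp}.

\begin{theorem}[Babai, Luks and Seress~\cite{BLS87}; see also~\cite{KLM99}]\label{thm:bls}
For permutation groups, the following are computable in NC: order, membership, pointwise
stabilizers of sets, normal closures, a composition series, and a normal series of
polylogarithmic length whose factors are direct products of simple groups.
\end{theorem}

By inserting derived subgroups, we may assume that each factor of the last series is
either abelian of squarefree exponent or a product of nonabelian simple groups. Orbits,
transversals of point stabilizers and systems of maximal blocks are easy to compute by
graph reachability. Hence so is the chain of pointwise stabilizers of $[1],[2],\dots,[n]$
in a group $G\leq\Sym(n)$, together with transversals. These transversals generate $G$,
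so we always keep at most $n^2$ generators.

\begin{lemma}\label{lem:tools}
The following tasks are easy.
\begin{enumerate}[label=(\alph*)]
\item Find an element of $G$ that extends a given partial map, if there is one. In
particular, lift elements and subgroups of $G^\Delta$ to $G$.
\item If $A$ normalizes $T$, compute $A\cap T$, and write a given $g\in AT$ as $at$ with
$a\in A$ and $t\in T$. Intersect polynomially many normal subgroups of a group.
\item Let $K<N$ be normal in $G$, with $N/K$ a product of nonabelian simple groups. Write
$N/K=\prod_v F_v$, where the $F_v$ are minimal normal subgroups of $G/K$. Compute the
kernels $Q_v$ of the projections $N\to F_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f$ be the partial map. The group $G\wr\Sym(2)$ acts on two copies of the domain,
and on unordered pairs of points. Compute the subgroup that fixes each pair
$\{(\alpha,1),(f(\alpha),2)\}$. One of its generators exchanges the two copies if and
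only if $f$ extends to an element of $G$, and such a generator displays an extension.

(b) The pairs $(a,at)$ form a group acting on two copies of the domain. The pointwise
stabilizer of the second copy gives $A\cap T$. By (a), we can find a pair whose second
entry is $g$. Many normal subgroups are intersected along a balanced binary tree.

(c) Multiply the terms of a composition series of $N$ by $K$. Each simple factor of $N/K$
appears as $X/Y$ for two consecutive terms, and $N$ acts on $X/Y$ by inner automorphisms.
Let $E$ be the first term of the stabilizer chain of $X$ for which $D=EY$ differs from
$X$. The chain gives at most $n$ representatives of the right cosets of $D$ in $X$. The
group $N$ permutes by conjugation the sets $s^{-1}Dt$, where $s$ and $t$ are
representatives, and this action can be computed by membership tests. The other simple
factors act trivially. The group $X$ does not, because either $D$ is not normal in $X$,
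or $D=Y$ and the sets are the elements of $X/Y$. So the kernel of the action, which is a
pointwise stabilizer, is the kernel of the projection to this simple factor. The groups
$Q_v$ are the intersections of the $G$-conjugacy classes of these kernels.
\end{proof}

Now let $K<N$ be normal in $G$, with $N/K$ abelian of squarefree exponent. A
\emph{submodule} is a normal subgroup of $G$ between $K$ and $N$. The \emph{radical} $R$
is the intersection of the maximal proper submodules. The module $N/R$ is semisimple.

\begin{lemma}\label{lem:modules}
It is easy to compute $R$. Given submodules $R\leq W\leq U$, it is easy to compute a
submodule $W'$ with $W'U=N$ and $W'\cap U=W$.
\end{lemma}

\begin{proof}
We treat each Sylow subgroup $V$ of $N/K$ separately. It is a vector space over
$\mathbb{F}_p$ with $p\leq n$, spanned by suitable powers of the generators of $N$. Those
that are not generated by $K$ and their predecessors form a basis. Each coordinate of a
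vector is found by $p$ membership tests. So we obtain the matrices by which the
generators of $G$ act, and linear algebra is in NC~\cite{Mul87}. Logarithmically many
rounds of forming all pairwise products give a basis of the algebra $\mathcal{A}$ that
these matrices generate.

Friedl and R\'onyai~\cite{FR85,Ron90} describe the Jacobson radical of $\mathcal{A}$ as
follows. Put $f_i(a)=p^{-i}\,\mathrm{Tr}(\tilde a^{p^i})\bmod p$, where $\tilde a$ is an
integer lift of $a$. Put $I_{-1}=\mathcal{A}$ and
$I_i=\{a\in I_{i-1}: f_i(ab)=0\text{ for all }b\in\mathcal{A}\}$. Then $f_i$ is well
defined and linear on the ideal $I_{i-1}$, and the radical is $I_l$ for
$l=\lfloor\log_p\dim V\rfloor$. This takes $O(\log n)$ linear systems, and the radical of
$V$ is $VI_l$. Finally, $W'/W$ is the kernel of a projection of $N/W$ onto $U/W$ that
commutes with $G$. Such a projection exists by semisimplicity, and is found by solving a
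linear system.
\end{proof}

\section{Subgroups of small index}

In this section, we show how to search the cosets of a subgroup in space close to the
logarithm of its index, however large the group is. Let $\kappa\geq1$ be an integer.

\begin{lemma}\label{lem:long}
Suppose that a list of permutations of $[n]$ is indexed by the strings of some length
$\Ot(\kappa)$, and that each entry is computable in space $\Ot(\kappa)$. Then the group
that they generate is computable in space $\Ot(\kappa)$.
\end{lemma}

\begin{proof}
Place the entries at the leaves of a binary tree of depth $\Ot(\kappa)$. Each inner node
joins the lists of its children and shortens the result to at most $n^2$ generators,
which is easy. When bits are recomputed on demand, only the nodes on one branch are
active at any time.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $P\leq\Sym(n)$. There is a list of elements of $P$, indexed and computable as in
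Lemma~\ref{lem:long}, that meets every left and right coset of every subgroup of index at
most $2^\kappa$. If membership in such a subgroup is easy, then the subgroup is
computable in space $\Ot(\kappa)$.
\end{lemma}

\begin{proof}
We use the generator of Nisan~\cite{Nis92}. For $S\geq\log r$, it stretches a seed of
$O(S\log r)$ bits to $r$ bits, in space $O(S\log r)$. Using its output instead of uniform
bits changes the acceptance probability of any read-once branching program of width $2^S$
by at most $2^{-S}$.

The product of one uniformly chosen element from each transversal of the stabilizer chain
is uniform in $P$. Choose each of these $n$ factors by reducing a number of
$a=\kappa+2\log n+2$ bits modulo the size of the transversal. The resulting distribution
is within $2^{-\kappa-2}$ of uniform. A program of width $2^{\kappa+a}$ can follow the
right coset that contains the partial product. So, with $S=\kappa+a$ and $r=na$, each
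right coset is reached for a fraction of at least $2^{-\kappa}-2^{-\kappa-2}-2^{-S}>0$ of
the seeds. Adding inverses takes care of left cosets.

By Schreier's lemma, the subgroup is generated by those of its elements that have the
form $gph^{-1}$, where $g$ and $h$ are on the list and $p$ is a generator of $P$. Apply
Lemma~\ref{lem:long}.
\end{proof}

\section{Imposing many constraints at once}

We do not know how to intersect arbitrary cosets in small space. The next lemma deals
with cosets that can be adjusted independently of each other. The one after it weakens a
given family of cosets to a family that can be intersected, without losing all effect on
any of its members.

\begin{lemma}\label{lem:indep}
Let $A\leq G$. For $i$ in a set of polynomial size, let $Q_i\leq M_i\leq G$ with $Q_i$
normal in $G$, and put $T_i=A\cap\bigcap_{j\neq i}Q_j$. Suppose that $AQ_i=G$ and
$M_iT_i=G$ for all $i$. Then it is easy to compute $A^*=A\cap\bigcap_i M_i$. Given
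elements $c_i\in G$, it is also easy to find $g\in A$ with $c_ig\in M_i$ for all $i$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:tools}(b) throughout. Factor each generator of $M_i$ according to
$G=AQ_i$. The factors in $A$, together with $A\cap Q_i$, generate $M_i\cap A$. The group
$T_i$ is normal in $A$, and $A=(M_i\cap A)T_i$. Two more factorizations therefore give
$t_i\in T_i$ with $M_ic_i=M_it_i$. For $j\neq i$, the group $T_j$ lies in $Q_i$ and so
fixes every right coset of $M_i$. Hence $g=\prod_i t_i^{-1}$ is as required.

Note that $g$ lies in $T=\prod_iT_i$. For each generator $a$ of $A$, apply the
construction with all $c_i$ equal to $a$. The resulting elements $ag$ lie in $A^*$ and
generate $A$ modulo $T$. So they generate $A^*$ together with $A^*\cap T$. A product
$\prod_jt_j$ with $t_j\in T_j$ lies in $M_i$ if and only if $t_i$ does. Thus $A^*\cap T$
is generated by the groups $(M_i\cap A)\cap T_i$.
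\end{proof}

\begin{lemma}\label{lem:layer}
Let $K<N$ be normal in $G$, with $N/K$ abelian of squarefree exponent or a product of
nonabelian simple groups. Let $S_e$, for $e\in E$, be polynomially many subgroups with
$S_eN=G$ and $S_eK\neq G$. From these groups alone, it is easy to compute subgroups
$M_e\geq S_e$ and their intersection $G'$ such that:
\begin{enumerate}[label=(\roman*)]
\item $G'N=G$, and given elements $c_e\in G$ it is easy to find $g\in G$ with
$c_eg\in M_e$ for all $e$;
\item if $L\leq S_e$ is normal in $G$ and $G'L=G$, then $S_e(G'\cap N)\neq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $E$ is empty, take $G'=G$. Otherwise, observe that $(S_e\cap N)K\neq N$ for every $e$.
In both cases below, $N$ will be transitive on the product of the coset spaces of the
$M_e$. This gives $G'N=G$.

\paragraph{The abelian case}
Let $E=[k]$ and let $R$ be the radical. The group $(S_e\cap N)K$ is normalized by $S_e$
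and by $N$, so it is a proper submodule. It lies in a maximal one, and hence
$W_e=(S_e\cap N)R$ is also proper. Put $U_0=N$ and $U_e=W_1\cap\dots\cap W_e$. By
Lemma~\ref{lem:modules}, choose for each $e$ a submodule $Q_e$ with
\[
Q_eU_{e-1}W_e=N\qquad\text{and}\qquad Q_e\cap U_{e-1}W_e=W_e .
\]
Then $Q_eU_{e-1}=N$ and $Q_e\cap U_{e-1}=U_e$. By induction,
$Q_1\cap\dots\cap Q_e=U_e$ and $|N:U_e|=\prod_{f\leq e}|N:Q_f|$. So $N$ maps onto
$\prod_eN/Q_e$. Put $M_e=S_eQ_e$, so that $M_e\cap N=Q_e$. Then $N$ is transitive as
claimed, and Lemma~\ref{lem:indep} applies with $A=G$. This proves (i). For (ii), we have
$G'\cap N=U_k\leq W_e$ and $S_eW_e\cap N=W_e\neq N$.

\paragraph{The nonabelian case}
Let $F_v$ and $Q_v$ be as in Lemma~\ref{lem:tools}(c). We turn $E$ into the edge set of a
multigraph on the indices $v$. Let $D_e$ be the image of $S_e\cap N$ in $N/K$. If $D_e$
projects to a proper subgroup of some $F_v$, we make $e$ a \emph{loop} at the first such
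$v$ and put $Q_e=Q_v$.

Otherwise, by Scott's lemma, there are $u\neq v$ such that $D_e$ projects to a proper
subgroup of $F_u\times F_v$. Take the first such pair. The projection meets $F_u$ in a
proper subgroup that is normalized by $F_u$ and by $S_e$. This subgroup is normalized by
$G$, so it is trivial. The same holds for $F_v$. Thus the projection is the graph of an
isomorphism $F_u\to F_v$. We make $e$ a \emph{link} between $u$ and $v$, and put
$Q_e=Q_u\cap Q_v$. All these cases are recognized by comparing group orders.

Select a spanning forest of the links. In each tree that carries a loop, select one loop
and take its vertex as the root. Root the other trees at their first vertex. Put
$M_e=S_eQ_e$ if $e$ is selected, and $M_e=G$ otherwise. For a selected $e$, the group
$F_v$ acts transitively on the cosets of $M_e$ if $v$ is an endpoint of $e$, and
trivially otherwise. Choosing components in the $F_v$ from the roots downwards, we see
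that $N$ is transitive on the product of the coset spaces.

We compute $G'$ and $g$ by $O(\log n)$ applications of Lemma~\ref{lem:indep}. Round
$j\geq0$ treats the selected links whose child endpoint has depth an odd multiple of
$2^j$. A final round treats the selected loops. In each round, $A$ is the intersection of
the groups $M_e$ of the earlier rounds, and the $c_e$ have been multiplied by the
elements found in those rounds. The required $g$ is the product of the elements found.

We check the hypotheses of the lemma. Call the components of the forest of earlier links
\emph{clusters}. The group $(A\cap N)/K$ is the direct product of one full diagonal
subgroup for each cluster, and $AN=G$. The endpoints of a link $e$ of the current round
lie in different clusters, so $AQ_e=G$. In round $j$, the cluster of the child endpoint
$v$ of $e$ consists of the descendants of $v$ at distance less than $2^j$. It contains no
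endpoint of another link of this round. So its diagonal subgroup lies in $T_e/K$, and it
is transitive on the cosets of $M_e$. In the final round, the clusters are the trees.
Each has at most one selected loop, and the same argument applies. This proves (i).

For (ii), let $e\in E$ be arbitrary. The group $N/Q_e$ is the product of the one or two
groups $F_v$ at the endpoints of $e$, and its $G$-invariant subgroups are the subproducts.
The image of $S_e\cap N$ in $N/Q_e$ contains none of these $F_v$. Hence
$[L,N]\leq L\cap N\leq Q_e$, that is, $L$ centralizes $N/Q_e$. The image $J$ of
$G'\cap N$ in $N/Q_e$ is therefore invariant under $G'L=G$. If $e$ is a link, its
endpoints lie in one tree, so $J$ lies in the graph of an isomorphism. If $e$ is a loop
at $v$, the tree of $v$ has a selected loop, so $J\neq F_v$. In both cases $J$ must be
trivial. Thus $S_e(G'\cap N)\subseteq S_eQ_e\neq G$.
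\end{proof}

\section{Graphs with small color classes}

The following theorem is the first half of our main result.

\begin{theorem}\label{thm:core}
Colored graphs with at most $n$ vertices and color classes of size at most $b$ have a
canonical form that is computable in space $\Ot(b)$.
\end{theorem}

\begin{proof}
Number the vertices so that the color classes are consecutive intervals, in the order of
their colors. A \emph{cell} is a union of one or two color classes. There are at most
$n^2$ cells. We write $x_e$ for the subgraph of a graph $x$ induced on the cell $e$.

A \emph{state} consists of a plan and an instance. The \emph{plan} lists generators of a
color-preserving permutation group $G$. For each cell $e$, it also lists a graph $y_e$ on
$e$, generators of a color-preserving group $P_e$ with $G^e\leq P_e\leq\Sym(e)$, and
generators of the stabilizer $H_e$ of $y_e$ in $P_e$. The \emph{instance} consists of a
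copy $x$ of the input and elements $c_e\in P_e$ with $x_e=y_e^{c_e}$.

Two states are \emph{equivalent} if their plans are identical as strings and their graphs
$x$ lie in the same $G$-orbit. Isomorphic inputs will give equivalent initial states, and
every step will preserve equivalence.

A cell $e$ is \emph{open} if $H_e\neq P_e$. An open cell is \emph{fresh} if $G^e=P_e$,
and \emph{stale} otherwise. When no cell is open, we have $x_e=y_e$ for all $e$. Then $x$
is determined by the plan, and we output it.

\paragraph{The initial state}
Let $G$ be the product of the symmetric groups on the color classes, and let $P_e=G^e$.
Let $y_e$ be the lexicographically least graph in the $P_e$-orbit of $x_e$. We find
$y_e$, $c_e$ and $H_e$ in space $\Ot(b)$, by listing the permutations of $e$ and using
Lemma~\ref{lem:long}.

\paragraph{Sweeping}
We describe an easy step that leaves all $y_e$, $P_e$ and $H_e$ unchanged and makes every
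fresh cell stale. Compute the series $G=N_0>\dots>N_\ell=1$ of Theorem~\ref{thm:bls},
refined as described there. We construct groups $G=G_\ell\geq\dots\geq G_0$, each
replacing its predecessor in the plan, such that
\begin{equation}\label{eq:inv}
G_iN_i=G,\qquad H_e\,(G_i\cap N_i)^e\neq P_e\ \text{ for every cell $e$ that is fresh for $G_i$.}
\end{equation}
This holds for $i=\ell$. For $i=0$, it says that no cell is fresh.

Given $G_{i+1}$, put $N=G_{i+1}\cap N_i$ and $K=G_{i+1}\cap N_{i+1}$. By
\eqref{eq:inv}, $N/K\cong N_i/N_{i+1}$. For a fresh cell $e$, let $S_e$ be the preimage
of $H_e$ in $G_{i+1}$, and lift $c_e$ to $G_{i+1}$. Again by \eqref{eq:inv},
$S_eK\neq G_{i+1}$. Let $E$ be the set of fresh cells with $S_eN=G_{i+1}$. Apply
Lemma~\ref{lem:layer} in the group $G_{i+1}$, and let $G_i$ be the resulting
intersection. Replace $x$ by $x^g$, and multiply the element $c_e$ of every cell by the
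restriction of $g$.

The new plan depends only on the old plan. The new orbit of $x$ consists of exactly those
$z$ in the old orbit that satisfy $z_e\in y_e^{M_e}$ for all $e\in E$. So equivalence is
preserved. Part (i) of the lemma gives $G_iN_i=G$. Suppose that $e$ is fresh for $G_i$,
and let $L$ be the kernel of the action of $G_{i+1}$ on $e$. Then $L\leq S_e$ and
$G_iL=G_{i+1}$. We get $S_e(G_i\cap N)\neq G_{i+1}$, by part (ii) if $e\in E$ and by the
definition of $E$ otherwise. Since $L\leq S_e$, this is the inequality in \eqref{eq:inv}.

\paragraph{Updating}
Let $e$ be stale with $|P_e:G^e|\leq2^\kappa$. We replace $P_e$ by $P'=G^e$ in space
$\Ot(\kappa)$. Take the first element $p$ on the list of Lemma~\ref{lem:hit} for $P_e$
such that $y_e^p$ lies in the $P'$-orbit of $x_e$. There is one, since the list meets
$c_eP'$. The condition on $p$ says that $p^{-1}hc_e\in P'$ for some $h\in H_e$. If such
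elements $h$ exist, they form a coset of $H_e\cap c_eP'c_e^{-1}$, which has index at most
$2^\kappa$ in $H_e$. So we can test the condition, and find $h$, by running through the
list for $H_e$.

Now replace $y_e$, $c_e$ and $H_e$ by $y_e^p$, $p^{-1}hc_e$ and $p^{-1}H_ep\cap P'$. The
last group has index at most $2^\kappa$ in $p^{-1}H_ep$, so Lemma~\ref{lem:hit} computes
it. The element $p$ depends only on the plan and on the $G$-orbit of $x$. Hence
equivalence is preserved. Updates of different cells do not depend on each other, so any
number of them can be carried out in one step that uses space $\Ot(\kappa)$.

\paragraph{The schedule}
Give fresh cells \emph{level} $0$. Give a stale cell the level $j\geq1$ for which
$2^{j-1}\leq\log_2|P_e:G^e|<2^j$. In each step, choose the least level $j$ that has the
largest number of open cells. If $j=0$, sweep. Otherwise, update all cells of level $j$.
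The choice depends only on the plan, and the step uses space $\Ot(2^j)$. Consider
\[
\Phi=\sum_{e\text{ open}}\bigl(\log_2|P_e|+\log_2|G^e|\bigr).
\]
Each term lies between $1$ and a bound $B=\Ot(b)$. No term ever increases, and no cell is
reopened. There are $J=O(\log n)$ levels, so the chosen level has at least $\Phi/(BJ)$
cells. The term of each of them drops by at least $2^{j-1}$. Thus the step multiplies
$\Phi$ by at most $\exp(-2^{j-1}/(BJ))$.

Initially $\Phi\leq n^2B$, and $\Phi\geq1$ as long as some cell is open. Hence the sum of
$2^{j-1}$ over all steps but the last is at most $BJ\ln(n^2B)$. For the last step,
$2^{j-1}\leq B$. By Fact~\ref{fact:comp}, the whole computation runs in space $\Ot(b)$.
\end{proof}

\section{Splitting large color classes}\label{sec:split}

From now on, let $d=\lceil\sqrt n\,\rceil$. A colored graph has \emph{color valence} at
most $c$ if every vertex has at most $c$ neighbors of each color. This section proves the
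following theorem.

\begin{theorem}\label{thm:valence}
Connected colored graphs with at most $n$ vertices and color valence at most $4d$ have a
canonical form that is computable in space $\Ot(d)$.
\end{theorem}

We refine the coloring in \emph{phases}. Let $C$ be a color class with more than $d$
vertices at the start of a phase. There are at most $d$ such classes. The phase must
\emph{split} each of them, which means dividing $C$ into color classes of size at most
$3|C|/4$. Until $C$ is split, we keep for it an auxiliary object called a handle. A
\emph{configuration} is the current colored graph together with the current handles.

A step may guess a tuple of vertices, which it individualizes at its end, and it may
fail. We maintain two properties.
\begin{enumerate}[label=(P\arabic*)]
\item Isomorphic configurations with corresponding guesses lead to isomorphic
configurations, or both fail.
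\item Every automorphism of the current colored graph preserves all current handles.
\end{enumerate}
Both are maintained by any step that commutes with isomorphisms. All steps will do so,
except the one in Section~\ref{sec:sym}.

\subsection{Handles}

A handle describes most of $C$ in terms of a set that is small enough for us to list its
permutations.

\begin{definition}
A \emph{handle} for $C$ consists of:
\begin{itemize}
\item a set $\Gamma$ of at most $5d$ vertices;
\item a set $D\subseteq C$ with $|D|>|C|/2$, and a map $\tau$ from $D$ to the subsets of
$\Gamma$;
\item a partition $\cB$ of $D$ into \emph{blocks}, which are unions of fibers of $\tau$
and have size at most $|C|/2$;
\item a coset $\Lambda=G\lambda$ of bijections $\Gamma\to[\,|\Gamma|\,]$, where
$G\leq\Sym(\Gamma)$ preserves the multiset $\tau(D)$ and permutes the sets $\tau(B)$ for
$B\in\cB$.
\end{itemize}
\end{definition}

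Thus $G$ acts on $\cB$ and preserves the sizes of blocks. The \emph{image} of the handle
consists of the group $\lambda^{-1}G\lambda$ and the $\lambda$-images of $\tau(D)$ and of
the sets $\tau(B)$. It does not depend on the choice of $\lambda\in\Lambda$. We encode
its group by applying Lemma~\ref{lem:long} to the lexicographic list of its elements. We
choose $G$-invariant objects, such as block systems, by running a deterministic algorithm
on the image and pulling the result back along $\lambda$. Such choices commute with
isomorphisms.

To \emph{cut} $\Lambda$ by an object $Z$ built over $\Gamma$ is to keep only those
$\lambda\in\Lambda$ for which $Z^\lambda$ is lexicographically least. This replaces $G$
by the stabilizer of $Z$. It takes space $\Ot(d)$ whenever two images of $Z$ can be
compared in this space.

To \emph{normalize} a handle, consider the orbits of $G$ on $\cB$, ordered by their
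images. If none of them covers more than $|C|/2$ vertices, refine the coloring of $C$ by
these orbits and $C\setminus D$. This splits $C$, and we discard the handle. Otherwise,
restrict $D$ to the orbit that does. It has at least two blocks. Merge them according to
a system of maximal blocks of imprimitivity. Now $G^{\cB}$ is primitive, and there are at
least two blocks, all of the same size.

\begin{lemma}\label{lem:start}
With a suitable guess of one vertex, we can in space $\Ot(d)$ either split $C$ or
construct a normalized handle for $C$.
\end{lemma}

\begin{proof}
Let $r$ be the largest radius for which every ball of radius $r$ contains at most half of
$C$. It exists because the graph is connected. Guess a vertex $v$ whose ball of radius
$r+1$ contains more than half of $C$, and fail on any other guess. For $u\in C$, let
$j(u)$ be the least color of a vertex of $\Nb(v)\cup\{v\}$ within distance $r$ of $u$, or
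$\infty$ if there is none. If no value is taken on more than half of $C$, refining by $j$
splits $C$.

Otherwise, let $D$ be the set on which the majority value is taken. This value is a
color. Let $\Gamma$ be the set of vertices of this color in $\Nb(v)\cup\{v\}$, so that
$|\Gamma|\leq4d+1$. Let $\tau(u)$ be the set of vertices of $\Gamma$ within distance $r$
of $u$. It is nonempty, so each fiber of $\tau$ lies in a ball of radius $r$. Take the
fibers as blocks, cut the set of all bijections by the multiset $\tau(D)$, and normalize.
\end{proof}

We distinguish three kinds of normalized handles by means of the following theorem.

\begin{theorem}[Cameron~\cite{Cam81}, Mar\'oti~\cite{Mar02}]\label{thm:cameron}
With four exceptions, a primitive group of degree $q$ either has order at most
$q^{1+\log q}$, or lies between $\Alt(m)^l$ and $\Sym(m)\wr\Sym(l)$ in the product action
on $l$-tuples of $k$-subsets of $[m]$, where $1\leq k\leq m/2$.
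\end{theorem}

A normalized handle is \emph{small} if $|G^{\cB}|\leq2^{\log^4n}$. Otherwise the second
alternative holds, and $m>\log^2n$ because $l\leq\log n$. We then speak of a
\emph{product handle} if $l\geq2$, and of a \emph{Johnson handle} of \emph{width} $m$ if
$l=1$.

In a Johnson handle, the blocks correspond to the $k$-subsets of $[m]$. For $i\in[m]$,
call the set of blocks that contain $i$ a \emph{point}. The group $G$ induces a giant on
the set $\Sigma$ of the $m$ points. We can recognize this case and find $\Sigma$ in space
$\Ot(d)$, working on the image. Try all $m$ and $k$ with $\binom mk=|\cB|$, all pairs
$g_1,g_2\in G$ and all blocks $B$. Let $a_1,a_2$ be fixed generators of $\Alt(m)$. Check
whether the orbit of $(B,[k])$ under $\langle(g_1,a_1),(g_2,a_2)\rangle$ is a bijection
between blocks and $k$-subsets, and whether $G$ permutes the resulting points. Take the
first success. Each $\lambda\in\Lambda$ then numbers the points by $1,\dots,m$.

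\subsection{Symmetries of small support}\label{sec:sym}

Put $s=5d+d\log^3n$. Let $A$ be the group generated by those automorphisms of the current
colored graph that move at most $s$ vertices. Each of them has a description of $\Ot(d)$
bits, so Lemma~\ref{lem:long} computes $A$ in space $\Ot(d)$. By (P2), $A$ acts on the
points of each Johnson handle, and it does so through its restriction to $\Gamma$. Call
the handle \emph{symmetric} if $A$ induces a giant on an orbit $\Delta\subseteq\Sigma$
with $|\Delta|>0.9m$.

\begin{lemma}\label{lem:sym}
There is a step that splits all classes with a symmetric handle. It makes no guess,
maintains (P1) and (P2), and runs in space $\Ot(d)$.
\end{lemma}

\begin{proof}
Let $\Delta_C$ be the large orbit of the symmetric handle for $C$. The derived subgroup
$A'$ maps into $\prod_C\Alt(\Delta_C)$ and onto each factor. By Scott's lemma, its image
is a direct product of diagonal subgroups. Since $|\Delta_C|>6$, two factors of the same
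diagonal subgroup are identified by a unique bijection $\Delta_C\to\Delta_{C'}$. We find
it as an orbit of $A'$ on $\Delta_C\times\Delta_{C'}$. For factors of different diagonal
subgroups, $A'$ is transitive on this product.

For the first class $C$ of each diagonal subgroup, choose any sequence of $|\Delta_C|-2$
distinct points of $\Delta_C$, for instance by using the order in which the input is
stored. Transport it to the other classes along the bijections. The group $\Alt(\Delta_C)$
is $(|\Delta_C|-2)$-transitive. Hence any two ways of making all these choices differ by
an element of $A'$, which by (P2) is an automorphism of the configuration.

For each $C$, take the shortest initial segment of its sequence whose points cover at
least a quarter of the blocks. It exists, because the whole sequence covers at least half
of them. Each point covers a fraction $k/m\leq1/2$, so the segment covers at most three
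quarters. Refine $C$ into the covered part of $D$, the rest of $D$, and $C\setminus D$,
and discard the handle. This splits $C$. The previous paragraph gives (P1). Property (P2)
persists, since the remaining handles are unchanged and the coloring has become finer.
\end{proof}

\subsection{Local certificates from a sample}\label{sec:cert}

For the remaining Johnson handles we need Babai's Unaffected Stabilizers Theorem.

\begin{theorem}[Babai~\cite{Bab16}]\label{thm:unaffected}
Let $H\leq\Sym(\Omega)$ with $|\Omega|\leq n$. Let $\psi\colon H\to\Sym(T)$ be a
homomorphism whose image is a giant, where $|T|>\max\{8,2+\log n\}$. Call
$\omega\in\Omega$ \emph{affected} if the image of its stabilizer is not a giant. Then the
image of the pointwise stabilizer of all unaffected elements is a giant.
\end{theorem}

\begin{lemma}\label{lem:cert}
After the step of Lemma~\ref{lem:sym}, and with a suitable guess of $d$ vertices, we can
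in space $\Ot(d)$ cut all remaining Johnson handles so that in each of them the new group
induces a giant on no orbit of more than $0.9m$ points.
\end{lemma}

\begin{proof}
Put $t=\log n+12$. Fix a remaining Johnson handle and a set $T$ of $t$ points. Let
$W\supseteq\Gamma$ be a set of vertices. The \emph{traces} on $W$ are the sets
$\Nb(z)\cap W$ for $z\notin W$. Let $\Loc(W)$ be the group of those permutations of $W$
that preserve the colored subgraph on $W$ and the set of traces, and that restrict on
$\Gamma$ to an element of $G$ mapping $T$ to itself. It acts on $T$, and it acts
faithfully on the disjoint union of $W$ and the set of traces, which has at most $n$
elements.

\paragraph{Growing a window}
Put $W_0=\Gamma$. Given $W_i$, take the first of the following cases that applies.
\begin{enumerate}
\item If $|W_i|>s$, stop and say that $T$ \emph{overflows}.
\item If $\Loc(W_i)$ does not induce a giant on $T$, stop and say that $T$ is
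\emph{broken}.
\item If no trace is affected, stop and say that $T$ is \emph{full}.
\item Otherwise, obtain $W_{i+1}$ by adding all vertices whose trace is affected.
\end{enumerate}
Suppose that $T$ is full, with last window $W$. By Theorem~\ref{thm:unaffected}, the
elements of $\Loc(W)$ that fix every trace still induce a giant on $T$. Extended by the
identity outside $W$, they are automorphisms of the colored graph that move at most $s$
vertices. They are also automorphisms for the coarser coloring that defined $A$. So every
even permutation of a full set is induced by an element of $A$.

\paragraph{The sample}
If $T$ overflows, its last window has more than $d\log^3n$ vertices outside $\Gamma$. A
sequence of $d$ independent uniform vertices misses them all with probability at most
$\exp(-\log^3n)$. Over all handles, there are at most $n^{t+1}$ sets $T$. Hence some
sequence $z_1,\dots,z_d$ meets the last window of every overflowing set outside the
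corresponding $\Gamma$. We guess such a sequence, and fail on any other. The windows are
always computed from the coloring before this guess.

To each $T$ that is not full we attach a \emph{certificate}. It is a structure on a
window of at most $s$ vertices. If $T$ is broken, it is the colored subgraph on the last
window together with the set of traces. If $T$ overflows, take the least $i$ such that
$W_{i+1}\setminus W_i$ contains some $z_j$, and then the least such $j$. The certificate
is the colored subgraph on $W_i$ with its set of traces, and with the trace of $z_j$
marked. This trace is affected. So in both cases, the elements of the group $\Loc(W)$ of
the window that preserve the certificate do not induce a giant on $T$.

\paragraph{Cutting}
Let $\bar a$ be an ordering of $T$. If $T$ is full, the \emph{type} of $\bar a$ is a
fixed symbol. Otherwise, let $W$ be the window of the certificate. Consider the
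bijections $\beta\colon W\to[\,|W|\,]$ whose restriction to $\Gamma$ lies in $\Lambda$
and numbers $\bar a$ by $1,\dots,t$. They exist, because $G$ is $t$-transitive on
$\Sigma$. The type of $\bar a$ is the least image of the certificate under these
bijections.

If two orderings of such a $T$ have the same type, attained by $\beta$ and $\beta'$, then
$\beta\beta'^{-1}$ lies in $\Loc(W)$, preserves the certificate, and maps the first
ordering to the second. Hence the orderings of a set that is not full do not all have the
same type.

We cut $\Lambda$ by the function that assigns to each $t$-tuple of distinct points its
type. Suppose that the new group induces a giant on an orbit $\Delta$ with
$|\Delta|>0.9m$. Then all such tuples from $\Delta$ have the same type, so all
$t$-subsets of $\Delta$ are full. Any two $6$-tuples of distinct points of $\Delta$ lie
in a common full set, and therefore in one orbit of $A$.

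Let $\Delta'\supseteq\Delta$ be the corresponding orbit of $A$ on points. A uniform
element of $A$ maps a given point of $\Delta'$ outside $\Delta$ with probability less
than $1/10$. So any six points of $\Delta'$ can be moved into $\Delta$ simultaneously.
Thus $A$ is $6$-transitive on $\Delta'$, and $6$-transitive groups are
giants~\cite{Cam81}. The handle was then symmetric and has been discarded, a
contradiction.

\paragraph{Space}
A window of at most $s$ vertices, and a bijection defined on it, can be stored in $\Ot(d)$
bits. We decide each of the four cases by listing the permutations of the window. The
same search decides membership in the next window, which we count before storing it.
Earlier windows are overwritten. Types, and the images of the type function under two
elements of $\Lambda$, are compared bit by bit with a constant number of nested searches
of this kind.
\end{proof}

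\subsection{The splitting procedure}

\begin{proof}[Proof of Theorem~\ref{thm:valence}]
A phase starts by applying Lemma~\ref{lem:start} to all classes with more than $d$
vertices. It then repeats the following iteration until no handle remains.
\begin{enumerate}
\item Apply Lemma~\ref{lem:sym}.
\item Cut the remaining Johnson handles as in Lemma~\ref{lem:cert}. For every other
handle, guess a tuple of $\log^4n$ vertices of $D$, with repetitions allowed, and cut by
the tuple of their $\tau$-values. The new group fixes the blocks of these vertices.
\item Normalize all handles.
\end{enumerate}
We claim that, for suitable guesses, a phase ends after $O(\log^2n)$ iterations. We
examine the three kinds of handles.

If the handle is small, some $\log^4n$ blocks have trivial pointwise stabilizer in
$G^{\cB}$, because fixing a block that is moved at least halves the order of the group.
Guess a vertex in each of them. All blocks are then fixed, and normalization splits $C$.

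For a product handle, guess vertices in two blocks that differ only in the first
coordinate. The new group preserves the partition of $\cB$ by the first coordinate. With
$q=\binom mk$, this partition has $q$ parts of size $q^{l-1}$. Unless normalization
splits $C$, there is an orbit with more than $q^l/2\geq\max\{q,q^{l-1}\}$ blocks. On this
orbit, the partition is a nontrivial system of imprimitivity. So normalization at least
halves $|\cB|$.

Now consider a Johnson handle of width $m$ that becomes a Johnson handle of width $m'$.
We show that $m'\leq0.9m$. Suppose not. The simple group $\Alt(m')$ is a section of the
group induced on $\Sigma$ after the cut, and hence of the group induced on one of its
orbits $\Delta$. In particular $|\Delta|\geq m'>0.9m$. The group on $\Delta$ is primitive,
since every simple section of an imprimitive group of degree at most $m$ is a section of
$\Sym(\lfloor m/2\rfloor)$. Its order is at least $m'!/2>4^m$. A primitive group of
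degree at most $m$ that is not a giant has order at most $4^m$~\cite{PS80}. So the group
is a giant, contrary to Lemma~\ref{lem:cert}.

The number of blocks never increases. A handle is therefore a product handle in at most
$\log n$ iterations. It is a Johnson handle in at most $O(\log n)$ consecutive
iterations, and it is small at most once. This proves the claim. After $O(\log n)$
phases, every color class has at most $d$ vertices.

Let a run fail if it exceeds these bounds. A run that does not fail applies
Theorem~\ref{thm:core} with $b=d$, restores the original colors, and yields a copy of the
input. We have shown that some run yields a copy. By (P1), isomorphic inputs yield the
same set of copies. The lexicographically least copy is thus a canonical form.

A run guesses $\Ot(d)$ vertices in total, so we can store all its guesses. Once they are
fixed, it is a composition of polylogarithmically many transformations, each computable
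in space $\Ot(d)$. By Fact~\ref{fact:comp}, we can list the runs and compare their
outputs in space $\Ot(d)$.
\end{proof}

\section{Canonization and the capturing theorem}

It remains to reduce the color valence of an arbitrary graph. Say that a vertex $v$
\emph{divides} a set $C$ if both $C\cap\Nb(v)$ and $C\setminus\Nb(v)$ have at least $d$
elements. Call a tuple of at most $d$ vertices \emph{good} if, after the coloring is
refined by adjacency to its entries, no vertex divides a color class.

\begin{lemma}\label{lem:zem}
Every colored graph with $n$ vertices has a good tuple. Given one, it is easy to obtain a
graph of color valence at most $4d$ by refining the coloring and complementing the edges
between some pairs of color classes. The construction commutes with isomorphisms.
\end{lemma}

\begin{proof}
The sum of $\max\{0,\lfloor|C|/d\rfloor-1\}$ over the color classes $C$ is at most
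$n/d\leq d$. It does not increase under refinement. It decreases when we refine by
adjacency to a vertex that divides a class. So a good tuple exists.

Take the coloring given by a good tuple. Refine it once more, by recording for each
vertex $v$ and each class $C$ whether $v$ is adjacent to more than half of $C$. For each
pair $C',D'$ of new classes, possibly equal, complement the edges between them if more
than half of the pairs in $D'\times C'$ are adjacent.

Only classes $C'$ with more than $4d$ vertices can violate the valence bound. Let
$C\supseteq C'$ be the class before the second refinement, and let $D'$ be any new class.
Either all vertices of $D'$ have fewer than $d$ neighbors in $C$, or they all have fewer
than $d$ non-neighbors in $C$. We complement precisely in the second case. Afterwards,
each vertex of $D'$ has fewer than $d$ neighbors in $C'$.
\end{proof}

\begin{theorem}\label{thm:main}
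There is a constant $c$ such that colored graphs with $n$ vertices have a canonical form
that is computable deterministically in space $O(\sqrt n\log^cn)$. In particular, graph
isomorphism is decidable within this space.
\end{theorem}

\begin{proof}
For each good tuple, construct the graph of Lemma~\ref{lem:zem}. Canonize its connected
components by Theorem~\ref{thm:valence}, with the same value of $n$ for all of them. Sort
the resulting colored graphs lexicographically and form their disjoint union. Then undo
the complementations and restore the original colors. This gives a copy of the input that
depends only on the isomorphism type of the input together with the tuple. Output the
least such copy over all good tuples. A tuple takes $\Ot(d)$ bits, and sorting and
minimizing need only a constant number of simultaneous computations.
\end{proof}

We turn to the logical consequence. A Boolean query on $\sigma$-structures is
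\emph{order-invariant} if it is closed under isomorphism. Following
Gurevich~\cite{Gur88}, a \emph{logic} has a decidable set of sentences, each of which
defines an order-invariant query. It \emph{captures} $\DSPACE[f(n)]$ if every
order-invariant query in this class is defined by a sentence, and every sentence can be
translated effectively into a machine that decides its query in space $O(f(n))$. Recall
that $n$ is the size of the domain.

\begin{theorem}\label{thm:logic}
Let $\sigma$ be a finite vocabulary of constants, unary functions and relations of arity
at most two. Let $f$ be space constructible with $f(n)=\Omega(\sqrt n\log^cn)$, where $c$
is as in Theorem~\ref{thm:main}. Then there is a logic that captures $\DSPACE[f(n)]$ on
all finite $\sigma$-structures. In particular, this holds for $\DSPACE[n^\alpha]$ for
every rational $\alpha>1/2$.
\end{theorem}

\begin{proof}
We encode a structure $\mA$ by a colored graph with $O(n)$ vertices. Color the elements
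of $\mA$ according to the unary relations and constants. For each binary relation $R$,
including the graph of each function, add two copies of the domain with two new colors.
Join each copied element to its original. Join the first copy of $a$ to the second copy
of $b$ if $R(a,b)$ holds. Canonize this graph and decode the result. We obtain, in space
$O(f(n))$, an ordered copy $\can(\mA)$ of $\mA$ that depends only on its isomorphism type.

The sentences of the logic are the pairs $(M,k)$ of a deterministic Turing machine and a
positive integer. A structure $\mA$ satisfies $(M,k)$ if $M$ accepts $\can(\mA)$ without
using more than $kf(n)+k$ work cells. Each sentence defines an order-invariant query. It
is evaluated in space $O(f(n))$ by simulating $M$, recomputing the bits of $\can(\mA)$ on
demand, and counting steps to detect loops. Conversely, let $M$ decide an order-invariant
query in space $kf(n)+k$. Since $\can(\mA)$ is isomorphic to $\mA$, the sentence $(M,k)$
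defines this query.
\end{proof}

The machines in this proof can be replaced by the sentences of any logic that captures
the class on ordered structures, evaluated on $\can(\mA)$.

\section{Discussion}

The main question left open is whether $\polylogspace$ has a logic on unordered graphs.
A canonical form in polylogarithmic space would give one, through the index logic with
partial fixed points of~\cite{FGTVV}. Our method balances about $n/b$ guessed bits
against a chain of about $b$ subgroups in each cell. Going below $\sqrt n$ seems to need
a way of descending through many members of such a chain in one easy step. We do not know
how to do this in general, even for $2$-groups.

Our reduction to small color classes uses distances and neighborhoods. It does not cover
relations of arity three or more, whose usual encodings as graphs enlarge the domain too
much. It would be interesting to extend Theorem~\ref{thm:logic} to all vocabularies, and
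to find a syntax for its logic that does not refer to a canonization algorithm.

Finally, the only time bound we obtain is the bound $2^{\Ot(\sqrt n)}$ implied by the
space bound. We do not know whether graphs can be canonized simultaneously in
quasipolynomial time and in space $n^{1-\varepsilon}$.

\begin{thebibliography}{99}

\bibitem{Bab16} L.~Babai, Graph isomorphism in quasipolynomial time, in: Proc.\ STOC
2016, pp.~684--697. Full version: arXiv:1512.03547.

\bibitem{Bab19} L.~Babai, Canonical form for graphs in quasipolynomial time: preliminary
report, in: Proc.\ STOC 2019, pp.~1237--1246.

\bibitem{BL83} L.~Babai, E.~M.~Luks, Canonical labeling of graphs, in: Proc.\ STOC 1983,
pp.~171--183.

\bibitem{BLS87} L.~Babai, E.~M.~Luks, \'A.~Seress, Permutation groups in NC, in: Proc.\
STOC 1987, pp.~409--420.

\bibitem{Cam81} P.~J.~Cameron, Finite permutation groups and finite simple groups, Bull.\
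London Math.\ Soc.\ 13 (1981) 1--22.

\bibitem{CF11} Y.~Chen, J.~Flum, Listings and logics, in: Proc.\ LICS 2011,
pp.~165--174.

\bibitem{DLNTW} S.~Datta, N.~Limaye, P.~Nimbhorkar, T.~Thierauf, F.~Wagner, A log-space
algorithm for canonization of planar graphs, arXiv:0809.2319 (2008).

\bibitem{DM96} J.~D.~Dixon, B.~Mortimer, Permutation Groups, Springer, 1996.

\bibitem{ES} M.~Elberfeld, P.~Schweitzer, Canonizing graphs of bounded tree width in
logspace, arXiv:1506.07810 (2015).

\bibitem{FGTVV} F.~Ferrarotti, S.~Gonz\'alez, J.~M.~Turull Torres, J.~Van den Bussche,
J.~Virtema, Descriptive complexity of deterministic polylogarithmic time and space,
arXiv:1903.03413 (2019).

\bibitem{FR85} K.~Friedl, L.~R\'onyai, Polynomial time solutions of some problems in
computational algebra, in: Proc.\ STOC 1985, pp.~153--162.

\bibitem{Gas62} W.~Gasch\"utz, Praefrattinigruppen, Arch.\ Math.\ 13 (1962) 418--426.

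\bibitem{GT26} V.~Goenka, A.~Thakkar, Two primes suffice for definable graph
canonisation, arXiv:2611.29358 (2026).

\bibitem{Gur88} Y.~Gurevich, Logic and the challenge of computer science, in: Current
Trends in Theoretical Computer Science, Computer Science Press, 1988, pp.~1--57.

\bibitem{HJ26} M.~Hajiaghayi, M.~JafariRaviz, Deterministic $n^{O(\log n)}$ graph
isomorphism algorithm via inherited decompositions, arXiv:2611.01399 (2026).

\bibitem{Imm86} N.~Immerman, Relational queries computable in polynomial time, Inform.\
and Control 68 (1986) 86--104.

\bibitem{KLM99} W.~M.~Kantor, E.~M.~Luks, P.~D.~Mark, Sylow subgroups in parallel,
J.~Algorithms 31 (1999) 132--195.

\bibitem{Lev26} M.~Levet, Parallel algorithms for group isomorphism via code equivalence,
arXiv:2604.13953 (2026).

\bibitem{Lin92} S.~Lindell, A logspace algorithm for tree canonization, in: Proc.\ STOC
1992, pp.~400--404.

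\bibitem{Luk82} E.~M.~Luks, Isomorphism of graphs of bounded valence can be tested in
polynomial time, J.~Comput.\ System Sci.\ 25 (1982) 42--65.

\bibitem{Luk86} E.~M.~Luks, Parallel algorithms for permutation groups and graph
isomorphism, in: Proc.\ FOCS 1986, pp.~292--302.

\bibitem{Mar02} A.~Mar\'oti, On the orders of primitive groups, J.~Algebra 258 (2002)
631--640.

\bibitem{Mul87} K.~Mulmuley, A fast parallel algorithm to compute the rank of a matrix
over an arbitrary field, Combinatorica 7 (1987) 101--104.

\bibitem{Nis92} N.~Nisan, Pseudorandom generators for space-bounded computation,
Combinatorica 12 (1992) 449--461.

\bibitem{PS80} C.~E.~Praeger, J.~Saxl, On the orders of primitive permutation groups,
Bull.\ London Math.\ Soc.\ 12 (1980) 303--307.

\bibitem{Ron90} L.~R\'onyai, Computing the structure of finite algebras, J.~Symbolic
Comput.\ 9 (1990) 355--373.

\bibitem{Sco80} L.~L.~Scott, Representations in characteristic $p$, in: The Santa Cruz
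Conference on Finite Groups, Proc.\ Sympos.\ Pure Math.\ 37, AMS, 1980, pp.~319--331.

\bibitem{Tor04} J.~Tor\'an, On the hardness of graph isomorphism, SIAM J.~Comput.\ 33
(2004) 1093--1108.

\bibitem{Var82} M.~Y.~Vardi, The complexity of relational query languages, in: Proc.\
STOC 1982, pp.~137--146.

\bibitem{ZKT85} V.~N.~Zemlyachenko, N.~M.~Korneenko, R.~I.~Tyshkevich, Graph isomorphism
problem, J.~Soviet Math.\ 29 (1985) 1426--1481.

\end{thebibliography}

\end{document}
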